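\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Wb}{\overline W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\sH}{\mathsf H}
\newcommand{\sN}{\mathsf N}
\newcommand{\sA}{\mathsf A}
\newcommand{\sm}{\mathsf m}
\allowdisplaybreaks

\title[Fluctuations of the FEP in higher dimensions]{Fluctuations and moderate deviations for the facilitated exclusion process in dimensions two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the facilitated exclusion process (FEP), or conserved lattice gas, on $\Z^d$, $d\ge2$, at any fixed density close enough to one. The dynamics is irreversible, and no formula for its invariant measures is known. We prove that each such density carries exactly one ergodic invariant measure. Under this measure the fluctuation field converges to an Ornstein--Uhlenbeck process obeying the Einstein relation, and satisfies a moderate deviation principle. The main step is a heat kernel estimate for the response to one additional hole, obtained by induction on scales.
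\end{abstract}

\maketitle

\section{Introduction}

In the facilitated exclusion process, a particle may jump to an empty neighbouring site only if it has an occupied neighbour. The model was proposed in \cite{RPV} as an example of an absorbing phase transition with a conserved density. The simulations of \cite{RPV,HL,ERSS} are mainly concerned with dimensions $d\ge2$.

The rigorous macroscopic theory is one-dimensional. Hydrodynamic limits were derived in \cite{BESS,BES}, stationary fluctuations in \cite{EZ}, and moderate deviations by Zhao \cite{Z}, following the scheme of \cite{GQ}. These works use the explicit invariant measures that exist for $d=1$. For $d\ge2$, Kim, Lee and Seo \cite{KLS} studied recurrent classes and transience times under a different, directional, facilitation rule. Erignoux, Roget, Shapira and Simon \cite{ERSS} based their scaling theory of the original model on fluctuating hydrodynamics and the Einstein relation. To our knowledge, neither has been justified at any density, and uniqueness of the active stationary state was also open.

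We settle these questions for all $d\ge2$ and all densities above some $\rho_0(d)<1$, and we prove moderate deviations for the fluctuation field. See Theorems \ref{thm:inv} and \ref{thm:main}.

The usual route is the Boltzmann--Gibbs principle \cite{BR,KL}. Its proofs, including the super-exponential one in \cite{Z} and the non-equilibrium one in \cite{LS}, compare the process with known reference measures. When these are unknown, one usually relies on attractiveness \cite{BGRS,GS}. Neither tool is available here. Moreover, the interaction is not weak: a jump that isolates a particle cannot be undone, and frozen checkerboard patches of every size may appear.

We instead add one hole and estimate its effect on later expectations. This response solves a discrete heat equation, with a source that is supported near the other holes and is of the size of the second derivatives of the response. Such a source is marginal, and we control it by renormalizing the diffusion coefficient. This is possible only where holes are spread out evenly, so we prove at the same time that dense patches of holes dissolve. Each estimate uses the other at a smaller scale. The first one identifies the integrand in the martingale representation of the fluctuation field, from which the limit theorems follow.

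Several ideas are borrowed. The running diffusion coefficient and the treatment of rare regions are modelled on the renormalization schemes of \cite{BK,SZ}, where the environment is given and mixing. The comparison with corrected quadratic polynomials comes from homogenization \cite{AL}. Section \ref{sec:relax} adapts the duality estimate of \cite{PS} and the div--curl argument of \cite{T}.

Section \ref{sec:model} contains the results. In Section \ref{sec:two} we state the two estimates and deduce the theorems. The estimates are proved in Sections \ref{sec:relax} and \ref{sec:resp}. Two lemmas about sparse holes are left to the appendix.

\subsection{Notation}
$B_R(y)$ is the cube of radius $R$ around $y$, and $g_x$ is the translate of a local function $g$. On $\Z^d$, $\nabla$ denotes forward differences and $\Delta$ the Laplacian. We write $p_s=e^{s\Delta}$ both for the heat kernel and for convolution with it. The probability kernel $\tilde p_s$ is proportional to $e^{-|x|/\sqrt{1+s}}$, so that $|\nabla^kp_\alpha|\le C(1+s)^{-k/2}\tilde p_s$ for $\alpha\asymp s$. We put $\Gamma_s(y)=s^{-d/2}(1+|y|/\sqrt s)^{-d-1}$.

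\section{Model and Results}\label{sec:model}

\subsection{The Facilitated Exclusion Process}
Let $\Omega=\{0,1\}^{\Z^d}$. The indicator of an active particle at $x$ is $a_x(\eta)=\eta_x(1-\prod_{y\sim x}(1-\eta_y))$. The FEP has generator
\[
\mathscr Lg(\eta)=\sum_x\sum_{y\sim x}a_x(\eta)(1-\eta_y)\{g(\eta^{x,y})-g(\eta)\},
\]
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged. Its semigroup is $P_t$. For $d=1$ this is the symmetric process of \cite{Z}.

\subsection{Invariant measures of the FEP}

\begin{theorem}\label{thm:inv}
For each $d\ge2$ there is $\rho_0<1$ such that the following holds for $\rho\in(\rho_0,1)$. There is exactly one invariant measure $\pi_\rho$ of density $\rho$ that is invariant and ergodic under translations. Starting from the Bernoulli measure of density $\rho$, every local $g$ satisfies
\[
|\E g(\eta(t))-\pi_\rho(g)|\le C(g,\rho)\,t^{-1/20}.
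\]
The active density $\rho_a(\rho)=\pi_\rho(a_0)$ is differentiable, and $1/2\le\rho_a'\le2$.
\end{theorem}

\subsection{Fluctuations and moderate deviations}
Define the diffusion coefficient, the mobility and the compressibility by
\begin{equation}\label{einstein}
D=\rho_a'(\rho),\qquad \sigma=(1-\rho)\rho_a(\rho),\qquad \chi=\sigma/D .
\end{equation}
We shall see that $\sigma$ is the mean rate of jumps across an oriented edge. Start the FEP from $\pi_\rho$. Given times $t_1,\dots,t_m\ge0$ and Schwartz functions $H_1,\dots,H_m$, let $X^N\in\R^m$ and $\Sigma\in\R^{m\times m}$ have entries
\[
X^N_k=\sum_x\big(\eta_x(N^2t_k)-\rho\big)H_k(x/N),\qquad
\Sigma_{kl}=\chi\int_{\R^d}H_k\,e^{|t_k-t_l|D\Delta}H_l .
\]

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\rho\in(\rho_0,1)$.
\begin{itemize}
\item[(i)] $N^{-d/2}X^N$ converges in law to $\mathcal N(0,\Sigma)$. That is, the fluctuation field converges in finite-dimensional distributions to the stationary solution of $dY=D\Delta Y\,dt+\sqrt{2\sigma}\,\nabla\cdot dW$. At a fixed time the limit is white noise of variance $\chi$, so the Einstein relation holds.
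\item[(ii)] There is $c_0>0$ such that, if $N^{d/2}\ll a_N\le N^{d/2+c_0}$, then $X^N/a_N$ satisfies the large deviation principle with speed $a_N^2/N^d$ and rate function $Q(z)=\sup_{\lambda\in\R^m}\{\lambda\cdot z-\frac12\lambda\cdot\Sigma\lambda\}$.
\end{itemize}
\end{theorem}

\begin{remark}
For $d=1$ one has $\rho_a=(2\rho-1)/\rho$, and \eqref{einstein} returns the coefficients $\sigma=A(\rho)$ and $\chi=B(\rho)$ of \cite{Z}.
\end{remark}

\begin{remark}
The method does not reach the critical density. Also, unlike the result of \cite{Z}, part (ii) concerns finitely many times and a polynomial window for $a_N$.
\end{remark}

\section{The two main estimates}\label{sec:two}

\subsection{Holes}
We work with $\xi=1-\eta$ and $q=1-\rho$. Let $\xi(t)$ be the process started from $\xi$, and let $E_q$ be the Bernoulli$(q)$ expectation. Put $i_x=(1-\xi_x)\prod_{y\sim x}\xi_y$ and $b_x=\xi_x+i_x=1-a_x$. A hole jumps from $x$ to $y\sim x$ at rate $c_{xy}=\xi_x(1-b_y)$, and
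\begin{equation}\label{grad}
c_{xy}-c_{yx}=b_x-b_y,\qquad \mathscr L\xi_x=\Delta b_x,\qquad i_x\le\frac1{2d}\sum_{y\sim x}\xi_y .
\end{equation}
In the basic coupling all copies use the same Poisson clocks on the edges. \emph{Finite speed} refers to the fact that influence travels a distance $R\ge C(1+t)$ in time $t$ with probability at most $e^{-cR}$.

To be able to add a hole anywhere, we enlarge $\Omega$ to $\bar\Omega=\Omega\cup\{\xi+\delta_y\}$. If $\xi_y=1$, the extra hole performs an independent walk with generator $\Delta$ until it is alone on its site. It then becomes an ordinary hole. The second identity in \eqref{grad} persists, with $b_x=\zeta_x+i_x(\zeta\wedge1)$. In particular, if there are finitely many holes, the dipole moment $\mathrm M(\zeta)=\sum_xx\zeta_x$ is a martingale. Linear statistics are extended to $\bar\Omega$ linearly, and other functions by $F(\zeta\wedge1)$. We write
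\[
u^F(y,\xi)=F(\xi+\delta_y)-F(\xi),\qquad F_\tau=P_\tau F,\qquad u_\tau=u^{F_\tau}.
\]
On functions of $(y,\xi)$, the operators $\nabla,\Delta,p_s$ act on $y$, while $\mathscr L,P_s$ act on $\xi$. Put $U_s=p_sP_s$.

Let $\psi_\tau=\Gamma_{s_0+\tau}$ with $s_0\ge1$, or $\psi_\tau\equiv1$. Finite speed and \eqref{grad} give
\begin{equation}\label{triv}
\begin{aligned}
|u_\tau|&\le C(1+\tau)^{C_d}\psi_\tau&&\text{if }|u_0|\le\psi_0,\\
|u_\tau-\phi|&\le C(1+\tau)^{C_d}\psi_\tau&&\text{if }F=\textstyle\sum_x\phi(x)\xi_x\text{ and }|\nabla^2\phi|\le\psi_0 .
\end{aligned}
\end{equation}

\subsection{Good configurations}
We fix parameters
\[
1/B\gg\kappa\gg1/M\gg\delta\gg\gamma_0\gg\gamma_1\gg\gamma\gg1/A\gg q,
\]
each small enough in terms of $d$ and the preceding ones. Constants $C,c$ may depend on all of them except $q$, whereas $C_d$ depends on $d$ only. Let $r_0$ be the power of four with $1\le qr_0<4$, and set
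\[
r_k=r_0^{2^k}\quad(k\ge-1),\qquad L=r_0^{1000\gamma_0},\qquad n_0=L^{1/100}.
\]
An event holds \emph{$r$-whp} if it fails with probability at most $\exp(-(r\vee r_0)^c)$.

Let $\varphi_r(x)=r^{-d/2}\exp(-\sqrt{1+|x/r|^2})$ and $\|w\|_{-1,r}^2=\langle w,(1-r^2\Delta)^{-1}w\rangle$. The deviation of the density and the number of holes near $x$ are measured by
\[
\theta_r(x,\xi)=\|\varphi_r(\cdot-x)(\xi-q)\|_{-1,r},\qquad \mathsf n_r(x,\xi)=r^d\sum_z\varphi_r(z-x)^2\xi_z .
\]
Put $f^r=p_{r^2}(\xi-q)$. By duality,
\begin{equation}\label{dual}
|f^r|\le C\theta_r,\qquad \mathsf n_r\le Cr^d(q+\theta_r),\qquad \theta_\lambda(0,\cdot)\le\|\varphi_\lambda f^r\|_2+Cr/\lambda,
\end{equation}
and $\theta_r\le C\theta_{r'}$ for $r\le r'\le2r$. Define $\vartheta_r$ and a floor $\epsilon_r$ by
\[
\begin{aligned}
\vartheta_r&=\min(1,r^\delta\theta_r),&\epsilon_r&=r^{-3\delta}&&\text{for }r\ge r_0,\\
\vartheta_r&=\min\Big(r_0^{-\delta}n_0,\ \frac{\mathsf n_r}{r^{d-\delta}+r_0^\delta n_0}\Big),\quad&\epsilon_r&=r_0^{-\delta}n_0^{-1/3}\quad&&\text{for }L^3\le r<r_0 .
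\end{aligned}
\]
The first estimate says that control at a large scale propagates to all smaller scales.

\begin{proposition}\label{prop:relax}
(a) Let $r\ge L^3$ be a power of two, let $s\ge0$, and let $\lambda$ be the least power of two with $\lambda\ge r\vee\sqrt s$. For every $\xi$ and $x$, $r$-whp,
\[
\sup_{s\le t\le s+1}\vartheta_r(x,\xi(t))\le C\max_{|x'-x|\le r_0^2}\vartheta_\lambda(x',\xi)+\epsilon_r .
\]
(b) Let $\nu$ be an ergodic invariant measure with hole density $q$, or a Ces\`aro limit point of the law started from Bernoulli$(q)$. Then $\nu((f^r_0)^2)\le Cr^{-2/5}$, and $\vartheta_r\le2\epsilon_r$ holds $r$-whp under $\nu$.
\end{proposition}

Given a \emph{horizon} $T\ge L$, put $\bar T=T\vee r_2$. The indices $k\ge-1$ with $r_k\le\bar T$ are called \emph{blocks}. Set
\[
K_k(y,\xi)=(T\wedge r_k^{4/\kappa})^{\gamma_1}\,r_k^{2\delta}\ \sup_{r,x}\ \vartheta_r(x,\xi)\Big(1+\frac{|x-y|}{(r\vee r_0)^M}\Big)^{-1},
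\]
where $r$ runs over the powers of two in $[r_k,\bar T]$, or in $[L^3,\bar T]$ if $k=-1$. The first factor is at most $r_k^{\gamma_0}$. Block $k$ is \emph{good} if $K_k\le r_k^{-\gamma}$ and \emph{regular} if $K_k\le r_k^\gamma$. We call $(y,\xi)$ good or regular \emph{on $[R,R']$} if every block with $R\le r_k\le R'\vee r_2$ is so, and \emph{above $R$} if $R'=T$. Constant factors in these thresholds affect none of the arguments, and we ignore them.

By Proposition \ref{prop:relax}(a), $r_k$-whp and uniformly over a unit time interval,
\begin{equation}\label{env}
\begin{aligned}
K_k(y,\xi(s))&\le CK_k(y,\xi)+r_k^{-\gamma_0},\\
K_k(y,\xi(s))&\le r_l^{-\delta/2}K_l(y,\xi)+r_k^{-\gamma_0}\qquad\text{if }k<l\text{ and }r_l^2\le s .
\end{aligned}
\end{equation}
In the first line we may take $C=1$ if $k\ge0$ and $r_k\ge(1+s)^4$. Indeed $\xi(s)-\xi$ is the divergence of the integrated current, so $\theta_r$ changes by at most $r^{-1/4}$, $r$-whp.

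The numbers $K_k$ increase with $T$. Their first factor is chosen to give the following property.
\begin{itemize}
\item[(H)] Let $L\le T'\le(4T)^{1-\gamma_1}\wedge R^{3/\kappa}$. A pair that is regular on $[R,T']$ for the horizon $T$ is good above $R$ for the horizon $T'$.
\end{itemize}
Indeed, on the blocks concerned that factor drops by at least $c\,{T'}^{\gamma_1^2}\ge r_k^{2\gamma}$.

\begin{lemma}\label{lem:interp}
Fix $c>0$. Suppose $\xi'-\xi=\sum_lv_l$, where the $v_l$ have disjoint supports in $B_R(y)$, each of at most two sites. The $v_l$ can be ordered so that all partial sums $\zeta=\xi+v_1+\dots+v_l$ satisfy
\[
K_k(z,\zeta)\le(1+\mathbf 1_{k=-1})\max\{K_k(z,\xi),K_k(z,\xi')\}+r_k^{-\gamma_0}\qquad(z\in B_{2R}(y),\ r_k\ge R^c).
\]
\end{lemma}

\begin{proof}
Add the $v_l$ at independent uniform times in $[0,1]$. At a fixed time, $\E\zeta$ is a convex combination of $\xi$ and $\xi'$. In the Hilbert seminorm defining $\theta_r$, the squared norms of the $v_l$ sum to at most $Cr^{-2}\log r$. By the bounded differences inequality, $\zeta-\E\zeta$ has norm at most $r^{-1/2}$, $r$-whp. Take a union bound over $r$, over $|x-y|\le r^{M+1}+2R$, and over a time grid of mesh $R^{-4d}$. With probability close to one this grid separates the $v_l$. For $r<r_0$ use $\zeta\le\xi+\xi'$.
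\end{proof}

The same concentration bound, with a Chernoff bound for $\mathsf n_r$, shows that block $k$ is good $r_k$-whp under $E_q$.

\subsection{The response to one hole}
The second estimate is the following.

\begin{proposition}\label{prop:resp}
There are $D_\infty\in[\frac12,2]$ and $\alpha(T)\in[T/2,2T]$, with $\alpha(T)/T\to D_\infty$, such that the following holds. Let $T\ge r_0$ and $s_0\ge r_0^2$, and let $(y,\xi)$ be good above $T^{2\kappa}$ for the horizon $T$.
\begin{itemize}
\item[(a)] If $F$ is bounded and continuous, with $|u_0|\le\Gamma_{s_0}$, then for $k=0,1$,
\[
|\nabla^k(u_T-p_{\alpha(T)}P_Tu_0)|(y,\xi)\le L^{-1}T^{-k/2}\,\Gamma_{s_0+T}(y).
\]
\item[(b)] If moreover $F=\sum_x\phi(x)\xi_x$ with $|\nabla^2\phi|\le\Gamma_{s_0}/s_0$, then $L^{-1}$ can be replaced by $C(q)/\log(T\wedge s_0)$.
\item[(c)] If $F=\sum_x\phi(x)\xi_x$ with $\phi$ finitely supported and $|\nabla^2\phi|\le1$, then $|u_T-p_{\alpha(T)}\phi|(y,\xi)\le C(q)T/\log T$.
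\end{itemize}
\end{proposition}

It has the following consequence, which is a quantitative form of local equilibrium.

\begin{lemma}\label{lem:local}
Let $r\ge r_0$ and $T=r^4$. Let $F$ be as in (a) with $s_0\le r^2$, and let $(0,\xi)$ be good above $T^{\kappa^2}$. Then
\begin{equation}\label{local}
|P_TF(\xi)-E_qP_TF|\le C\sum_y\Gamma_T(y)|f^r_y|+Cr^{-1/4}.
\end{equation}
For $F=(p_{r^2}i)_0$ the first $C$ can be replaced by $C/L$. If $s_0=r^2$, then $|F(\xi(T))-P_TF(\xi)|\le r^{-1/4}$ holds $r$-whp.
\end{lemma}

\begin{proof}
Let $\xi'$ be a Bernoulli sample, and divide $B_{T^{M+2}}(0)$ into cells of side $r^{5/4}$. In each cell, match as many holes of $\xi\setminus\xi'$ as possible with holes of $\xi'\setminus\xi$. The number of unmatched holes in a cell is at most the sum over the cell of $|f^r(\xi)|+|f^r(\xi')|+Cr^{-1/4}$, and $E_q|f^r|\le C/r$. Move the matched holes and add or remove the others, in the order given by Lemma \ref{lem:interp}.

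By \eqref{triv}, sites with $|y|\ge T^{C_d}$ contribute less than $1/r$ in total. At the other sites the intermediate configurations are good, since $M$ is large. By (a), adding or removing a hole at $y$ costs $C\Gamma_T(y)$, and moving one costs $Cr^{5/4}T^{-1/2}\Gamma_T(y)$. This gives \eqref{local}.

For $F=(p_{r^2}i)_0$, the function $u_0(y,\cdot)$ vanishes unless a hole is near $y$. By \eqref{env} the density at scale $r_0$ at time $T$ has mean at most $r_0^{-\delta/2}$. Hence $|u_T|\le C\Gamma_T/L$.

For the last assertion, consider the martingale $F_{T-t}(\xi(t))$. Use (a) with horizon $T-t$ if $T-t\ge T^\kappa\vee r_0$, and \eqref{triv} if $T-t\le T^\kappa$. For $T^\kappa\le T-t\le r_0$, use the bound \eqref{gradient} below. By \eqref{env}, $r$-whp the jumps and the predictable variation are at most $1/r$. Freedman's inequality concludes the proof.
\end{proof}

Propositions \ref{prop:relax}(a) and \ref{prop:resp} are proved together by induction. For scales up to $\lambda$, Section \ref{sec:relax} uses both of them only up to $\lambda^{1/10}$, and uses neither if $\lambda\le r_3$. For the horizon $T$, Section \ref{sec:resp} uses Proposition \ref{prop:relax}(a) up to the scale $\bar T$, and its own results for horizons at most $(4T)^{1-\gamma_1}$.

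\subsection{Proof of Theorem \ref{thm:inv}}
In this subsection and the next, constants may depend on $q$, locally uniformly. Let $\nu$ be as in Proposition \ref{prop:relax}(b). Apply \eqref{local} to a multiple of $g$ and integrate with respect to $\nu$. This gives $|\nu(g)-E_qP_Tg|\le C(g)T^{-1/20}$. Hence all such $\nu$ equal the limit $\pi$ of the law started from Bernoulli$(q)$. Lemma \ref{lem:local} also gives, for large $r$,
\begin{equation}\label{lln}
|(p_{r^2}g)_0-\pi(g)|\le r^{-c}\qquad\text{$r$-whp under }\pi,
\end{equation}
so $\pi$ is ergodic.

Let $\Phi(q)=\pi(b_0)=1-\rho_a(1-q)$ and $\Phi_T(q')=T^{-1}\int_0^TE_{q'}P_sb_0\,ds$. Then $|\Phi_T-\Phi|\le CT^{-1/20}$ near $q$. Take $F=\sum\phi(x)\xi_x$, with $\phi=|x|^2$ on $B_{T^2}(0)$ and smoothly cut off outside. By \eqref{grad}, finite speed and Russo's formula,
\[
E_{q'}[u_T(0,\xi)\mid\xi_0=0]=2dT\,\Phi_T'(q')+o(1).
\]
If $|q'-q|\le T^{-4\delta}$, a Bernoulli$(q')$ sample is $T$-whp good above $T^{2\kappa}$. So Proposition \ref{prop:resp}(c) and \eqref{triv} give $\Phi_T'(q')=D_\infty+o(1)$, uniformly in such $q'$. Since $4\delta<1/20$, the choice $T=|q'-q|^{-1/(4\delta)}$ shows that $\Phi'(q)=D_\infty$. Thus $D=D_\infty$. \qed

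\subsection{Proof of Theorem \ref{thm:main}}
Run the stationary process over all real times, and let $F=\sum\phi(x)\xi_x$ with $\phi=H(\cdot/N)$. By \eqref{local}, $P_TF\to\pi(F)$ in probability. Therefore
\begin{equation}\label{mart}
F(\xi(t))-\pi(F)=\sum_x\sum_{y\sim x}\int_{-\infty}^t\big[u_{t-s}(y,\xi(s-)-\delta_x)-u_{t-s}(x,\xi(s-)-\delta_x)\big]\,dM_{xy}(s),
\end{equation}
where $M_{xy}$ is the compensated count of hole jumps from $x$ to $y$.

Put $\tau=t-s$ and replace the bracket by $p_{\alpha(\tau)}\phi(y)-p_{\alpha(\tau)}\phi(x)$, with $\alpha(\tau)=\tau$ for $\tau<r_0$. We estimate the predictable variation of the error. By \eqref{triv}, the regions $\tau\le N^c$ and $|x|\ge(N+\tau)^C$ contribute $o(N^d)$, for suitable $c$ and $C$. By Proposition \ref{prop:relax}, $N$-whp all remaining pairs are good above $\tau^{2\kappa}$. On this event Proposition \ref{prop:resp}(b), with $s_0=N^2$, bounds their contribution by
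\[
\frac{C}{(\log N)^2}\int_{N^c}^\infty\frac{N^{2d}\,d\tau}{\tau(N^2+\tau)^{d/2}}\le\frac{CN^d}{\log N}.
\]
On the same event all integrands are bounded.

We have $\pi(c_{xy})=\sigma$, by \eqref{mobility} below. By \eqref{lln} with $r=\sqrt N$, the rates in the predictable variation of the main term can $N$-whp be replaced by $\sigma$. Moreover $2\sigma\int_0^\infty\langle\nabla e^{sD\Delta}H,\nabla e^{(s+t)D\Delta}H'\rangle\,ds=\chi\langle H,e^{tD\Delta}H'\rangle$.

Consequently, outside an event of probability $e^{-N^c}$, $\lambda\cdot X^N$ is the terminal value of a martingale with bounded jumps and predictable variation $N^d(\lambda\cdot\Sigma\lambda+o(1))$. The martingale central limit theorem gives (i). For (ii), take $2c_0<c$, so that the exceptional event is negligible at speed $a_N^2/N^d$. Stop the vector martingale when its predictable variation exceeds its limit. Since $a_N/N^d\to0$, the exponential martingale shows that its normalized logarithmic moment generating function tends to $\frac12\lambda\cdot\Sigma\lambda$. The G\"artner--Ellis theorem applies. \qed

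\section{Relaxation of the density}\label{sec:relax}

In this section we prove Proposition \ref{prop:relax}.

\subsection{A quadratic identity}
For a symmetric kernel $J$, \eqref{grad} gives
\begin{equation}\label{quad}
\mathscr L\sum_{x,z}J(x,z)\xi_x\xi_z=2\sum_{x,z}\Delta_xJ(x,z)\,b_x\xi_z+\sum_x\sum_{y\sim x}c_{xy}\{J(x,x)+J(y,y)-2J(x,y)\}.
\end{equation}
For $J(x,z)=\int_s^{s'}p_v(x-z)\,dv$, the last bracket equals $(p_s(0)-p_{s'}(0))/d$. When $s=0$ the right side of \eqref{quad} becomes
\begin{equation}\label{virial}
2\sum_{x,z}p_{s'}(x-z)b_x\xi_z-\frac1d\sum_x\sum_{y\sim x}\big(\xi_xb_y+p_{s'}(0)c_{xy}\big).
\end{equation}
The double sum of $\xi_xb_y$ counts the blocked jumps, and is at least $2d\sum_xi_x$. For the ergodic measure $\pi$, which has the lattice symmetries, we take expectations per site and let $s'\to\infty$. This gives $\pi(\xi_xb_y)=q\pi(b_0)$ for $x\sim y$, that is,
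\begin{equation}\label{mobility}
\pi(c_{xy})=q(1-\pi(b_0))=\sigma .
\end{equation}

Put $\bar b_r=E_qP_{r^4}b_0$ and $\beta^r=p_{r^2}b-\bar b_r$. Let $\mathcal M(\Lambda)$ be the set of laws that change by at most $(t+|x|)/\Lambda$ in total variation under time evolution by $t$ and translation by $x$. For $\nu\in\mathcal M(\Lambda)$ and $r'\le r$, the per-site forms of \eqref{quad} and \eqref{virial} give
\begin{equation}\label{divcurl}
\begin{gathered}
\big|\nu(f^r\beta^r)-\nu\big(f^{r'}(p_{r'^2}b-\bar b_r)\big)\big|\le C(r'^{-d}+r^3/\Lambda),\\
\nu(i_0)\le\nu(p_{r^2}\xi\cdot p_{r^2}b)+Cr^3/\Lambda .
\end{gathered}
\end{equation}
Here and below, fields without a site index under $\nu$ are evaluated at the origin.

The measures in Proposition \ref{prop:relax}(b) satisfy
\begin{equation}\label{apriori}
\nu(f^r\beta^r)\le Cr^{-d}.
\end{equation}
In the ergodic case, let the larger scale in \eqref{divcurl} tend to infinity. For Ces\`aro averages over $[0,t]$, use $G=\int_{2r^2}^{2t^4}p_v\,dv$. The quantity $\sum_xG(x)\operatorname{Cov}(\xi_0(s),\xi_x(s))$ is nonnegative and is at most $C\log t$ at $s=0$. By \eqref{quad} and finite speed, its derivative on $[0,t]$ is $-2\E(f^r\beta^r)+O(r^{-d})+o(1)$ as $t\to\infty$. This proves \eqref{apriori}.

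\subsection{Two inequalities for almost invariant laws}

\begin{lemma}\label{lem:sector}
Let $r$ exceed a large constant, and put $\Lambda=r^{5M}$ and $c_r=\frac1{10}+\frac1{\log r}$. Write $f=f^r$ and $\beta=\beta^r$. Every $\nu\in\mathcal M(\Lambda^3)$ satisfies
\begin{align}
\nu\big(c_r(f^2+\beta^2)-f\beta\big)&\le r^{-2/5},\label{S}\\
\nu\big(|\beta-f|-L^{-1/2}|f|-\Lambda^{7\delta}f^2\big)&\le r^{-1/5}.\label{O}
\end{align}
\end{lemma}

\begin{proof}
Suppose first that $r\le r_0$, so that $q$ and $\bar b_r$ are $O(1/r)$. By \eqref{grad}, $h=p_{r^2}\xi$ satisfies $h\le p_{r^2}b\le2h+C/r^2$. This gives \eqref{S}. The second line of \eqref{divcurl} gives $\nu(i_0)\le2\nu(h^2)+C/r$, and \eqref{O} follows.

Now let $r>r_0$, and assume the lemma for $r'=r^{1/4}$. Let $\nu_\xi$ be the law of $\xi(s)$ translated by $x$, with $s$ uniform in $[\Lambda^2/2,\Lambda^2]$ and $x$ uniform in $B_\Lambda(0)$. Then $\nu_\xi\in\mathcal M(\Lambda/C)$, and $\int\nu_\xi\,d\nu(\xi)$ is within $C/\Lambda$ of $\nu$. Call $\xi$ \emph{flat} if $\theta_\Lambda(0,\xi)\le\Lambda^{-3\delta}$. By \eqref{dual},
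\begin{equation}\label{notflat}
\nu(\text{not flat})\le C\Lambda^{6\delta}\big(\nu(f^2)+\Lambda^{-1}\big).
\end{equation}

If $\xi$ is flat, Proposition \ref{prop:relax}(a) shows that a sample of $\nu_\xi$ satisfies the hypothesis of Lemma \ref{lem:local}, $r$-whp. We apply that lemma to $p_{r^2}i$ and use the almost invariance of $\nu_\xi$. In both $L^1(\nu_\xi)$ and $L^2(\nu_\xi)$ we obtain
\begin{equation}\label{flat}
\|\beta-f\|\le CL^{-1}\|f\|+Cr^{-1/4}.
\end{equation}
Together with \eqref{notflat}, this proves \eqref{O}.

Next we compare the two centerings. For a Ces\`aro limit $\pi'$, \eqref{apriori} and \eqref{S} at scale $r'$ show that $f^{r'}$ and $\beta^{r'}$ have $L^2(\pi')$ norms at most $Cr'^{-1/5}$. By Jensen's inequality and \eqref{O}, also $\pi'|\beta^r|\le Cr'^{-1/5}$. Hence $|\bar b_r-\bar b_{r'}|\le Cr'^{-1/5}$.

Let $\mathsf s$ be the integrand in \eqref{S}. For flat $\xi$, \eqref{flat} gives $\nu_\xi(\mathsf s)\le-\frac1{10}\nu_\xi(f^2)+Cr^{-1/2}$. For arbitrary $\xi$ we use \eqref{S} at scale $r'$, \eqref{divcurl}, Jensen's inequality and $c_{r'}-c_r=3/\log r$. They give
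\[
\nu_\xi(\mathsf s)\le-\nu_\xi(f^2)/\log r+Cr'^{-2/5}\log r .
\]
Integrate over $\xi$. The last error occurs only when $\xi$ is not flat. Since $\Lambda^{6\delta}r'^{-2/5}(\log r)^2$ is small, \eqref{notflat} shows that it is absorbed by the negative term. This proves \eqref{S}.
\end{proof}

\subsection{Passing to a smaller scale}

\begin{lemma}\label{lem:descent}
Fix $R\ge4$, and let $q$ be small enough in terms of $R$. Let $\lambda\ge r_0/R$ and $\theta=\theta_\lambda(0,\xi)+\lambda^{-5\delta}$. Then, $\lambda$-whp:
\begin{itemize}
\item[(i)] $\theta_\lambda(0,\xi(t))\le C_d\theta$ for $t\le\lambda^2$;
\item[(ii)] if $\theta\le\lambda^{-\delta/2}$, then $\theta_{\lambda/R}(0,\xi(t))\le C_d\theta$ for $\lambda^2/2\le t\le\lambda^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $r=\lambda^{1/(1000M)}$, so that $\Lambda=\lambda^{1/200}$ and $r^{-1/10}\le\theta$. Write $\varphi=\varphi_\lambda$. Divide time into intervals of length $C\Lambda^3$. Given the past, the law averaged over such an interval, and over space with weight $\varphi^2$, belongs to $\mathcal M(\Lambda^3)$. By Azuma's inequality, $\lambda$-whp the bounds \eqref{S} and \eqref{O} hold up to a constant factor with $\nu$ replaced by $\lambda^{-2}\int_0^t\sum_x\varphi^2$, for all $t\le\lambda^2$.

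Let $\mathcal H=\|\varphi f\|^2_{-1,\lambda}$, so that $|\mathcal H^{1/2}-\theta_\lambda|\le Cr/\lambda$. With $v=(1-\lambda^2\Delta)^{-1}(\varphi f)$ we have $\mathcal H=\|v\|_2^2+\lambda^2\|\nabla v\|_2^2$ and $\lambda^2\Delta v=v-\varphi f$. Since $\mathscr Lf=\Delta\beta$,
\[
\lambda^2\mathscr L\mathcal H\le2\lambda^2\langle\Delta(\varphi v),\beta\rangle+Cr^{-d}\le-2\langle\varphi f,\varphi\beta\rangle+C_d\mathcal H^{1/2}\|\varphi\beta\|_2+Cr^{-d}.
\]
The martingale part of $\mathcal H$ has predictable variation at most $C\lambda^{-d}$ up to time $\lambda^2$. So \eqref{S} and Gronwall's lemma give
\begin{equation}\label{energy}
\sup_{t\le\lambda^2}\mathcal H+\lambda^{-2}\int_0^{\lambda^2}\|\varphi f\|_2^2\,dt\le C_d\theta^2,
\end{equation}
which proves (i).

In case (ii), \eqref{O} and \eqref{energy} give $\lambda^{-2}\int\sum\varphi^2|\beta-f|=o(\theta)$ as $q\to0$. Let $\ell=\lambda R^{-d-2}$. Apply Duhamel's formula to $\mathscr Lf=\Delta f+\Delta(\beta-f)$. For $\lambda^2/4\le t\le\lambda^2$ it yields
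\[
|p_{\ell^2}f|(x)\le\big(C_d\theta+C(R)\,o(\theta)+\lambda^{-1/2}\big)e^{2|x|/\lambda},
\]
where the last term bounds the martingale. The remaining part $f-p_{\ell^2}f$ contributes at most $C_d(R\ell/\lambda)R^{d/2}\|\varphi f\|_2$ to $\theta_{\lambda/R}$. By \eqref{energy}, every interval of length $(\lambda/R)^2/2$ contains a time at which $\|\varphi f\|_2\le C_dR\theta$. At the first such time $\theta_{\lambda/R}\le C_d\theta$. From that time on we use (i) at scale $\lambda/R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:relax}]
(a) Let $r\ge r_0$. If $r\ge\sqrt s$, use Lemma \ref{lem:descent}(i). Otherwise we may assume that $\vartheta_\lambda$ is small. Fix $R$ with $R^\delta\ge2C_d$ and put $\lambda_l=R^{-l}\sqrt s$. Apply (ii) at the times $s-\lambda_l^2$. Each step gives $\vartheta_{\lambda_{l+1}}\le\frac12(\vartheta_{\lambda_l}+\lambda_l^{-4\delta})$, and the failure probabilities are summable. Stop when $\lambda_l\asymp r$ and finish with (i).

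For $r<r_0$, first descend in this way to the scale $r_0$, if $s>r_0^2$. By \eqref{dual}, $\mathsf n_{r_0}/r_0^{d-\delta}\le Cr_0^\delta(\theta_{r_0}+q)$. Then continue with Lemma \ref{lem:sparse} in place of Lemma \ref{lem:descent}. Its hypothesis holds unless the claimed bound exceeds the cap in the definition of $\vartheta_r$.

(b) The first assertion follows from \eqref{apriori} and \eqref{S}. By \eqref{dual}, it implies $\vartheta_\lambda\to0$ in $\nu$-probability as $\lambda\to\infty$. Let $s\to\infty$ in (a).
\end{proof}

\section{The response to one hole}\label{sec:resp}

In this section we prove Proposition \ref{prop:resp}. The horizon $T$ is fixed, and all times are at most $4T$. It suffices to consider finitely many holes, since the bounds are uniform in their number.

\subsection{Weights and norms}
Put $t_0=r_0^2$ and $t_*=r_0^{1/(\kappa\delta)}$. We define \emph{levels} $t_j$ and intermediate scales $s_l=s_l(j)$,
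\[
t_j\ll s_1\ll s_2\ll s_3=s_2^2\ll s_4\ll t_{j+1}.
\]
Each of $s_1,s_2,s_4,t_{j+1}$ is a large fixed power of its predecessor. These powers are chosen after $\delta$ and before $\gamma_0$. In particular $s_1\ge t_*$. For $0\le j\le\infty$ define
\[
W^{(j)}(y,\xi)=\prod_k\min\Big\{\max(1,K_k^A),\ \ r_k^B\prod_{i\ge j:\ s_1(i)<r_k^{20}}s_3(i)^{d+6}\Big\}.
\]
The second entry is the \emph{cap} of block $k$. It is at most $r_k^{C(\delta)}$, so a block below its cap is regular. The weights decrease in $j$. We write $W=W^{(\infty)}$, and we let $\Wb_s$ be the product of the factors of $W^{(0)}$ with $r_k\ge s^{1/8}$. Every $W^{(j)}$ has the following properties.
\begin{itemize}
\item[(W1)] For fixed $p$, $\|W^{(j)}(y',\xi(s))\|_p\le C\big(1+\frac{|y-y'|}{s+r_0}\big)^CW^{(j)}(y,\xi)$. If $K_k\le r_k^{\gamma_0}$ for a block with $s^\kappa\le r_k\le\sqrt s$, the factors below $k$ may be dropped on the right.
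\item[(W2)] Changing boundedly many sites, or rearranging the holes in a box of radius $2L^2$, changes the weight by a bounded factor. A rearrangement of radius $R\ge r_0$ changes the product over $r_k\ge R^{4d}$ by a bounded factor. Moving $y$ by $R$ changes the product over $r_k^M\ge R$ by a bounded factor.
\end{itemize}
Property (W2) is immediate from the definitions. For (W1), suppose that the bounds of Proposition \ref{prop:relax}(a) hold in all blocks. The blocks above $(1+s)^4$ hardly change, and there are boundedly many between $s^\kappa$ and $(1+s)^4$. In the lower blocks, the supremum defining $K_k$ is bounded, up to its floor, by a constant times a single number, the initial supremum above $s^\kappa$. Hence only boundedly many of their factors can increase, each by a constant. If instead $k$ is the largest block in which the bounds fail, we lose $r_k^C$, with probability $e^{-r_k^c}$.

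For a function $w(y,\xi)$, let $\nabla'w=w(y,\xi^{y,y+e})-w(y,\xi)$, where $e$ is a unit vector. Let $\Hess w$ be the largest absolute value of the entries of $\nabla^2w$ and $\nabla'(\nabla w)$. A positive function $\psi(y)$ \emph{has scale $\ell$} if $\psi(y')\le\psi(y)(1+|y-y'|/\ell)^{1/\gamma_0}$. All our $\psi$ have scale at least $r_0$. Relative to $\psi$, define
\[
\sH_j(F)=\sup\frac{\Hess u^F}{\psi W^{(j)}},\qquad
\sm_s(F)=\sup_{\text{regular above }s^\kappa}\frac{|\nabla'\nabla U_su^F|}{\psi\Wb_s},
\]
and $\|F\|_j=\sH_j(F)+\max_{1\le i\le j}t_i^{1/100}\sm_{t_i}(F)$.

\begin{lemma}[Taylor's formula]\label{lem:taylor}
Let $\xi^0,\dots,\xi^m$, $m\le CR^d$, be such that each is obtained from the previous one by relocating one hole inside $B_R(y)$. Suppose that $\Hess w\le h$ on $B_{2R}(y)$, for all rearrangements that differ from some $\xi^l$ at a bounded number of sites. Then, for $z\in B_R(y)$, we have $|\nabla w(z,\xi^l)-\nabla w(y,\xi^0)|\le CR^{C_d}h$ and
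\begin{multline*}
\big|F(\xi^m+\delta_z)-F(\xi^0+\delta_y)-\nabla w(y,\xi^0)\cdot\mathrm M(\xi^m+\delta_z-\xi^0-\delta_y)\big|\\
\le CR^{C_d}h+2(m+1)\max_{l,\ x\in B_R(y)}|u^F-w|(x,\xi^l).
\end{multline*}
For $m=1$ the first bound improves to $CRh$.
\end{lemma}

\begin{proof}
A relocation is carried out by advancing in turn the holes on a path between its endpoints. This takes $O(R)$ exchanges and alters at most four sites at any moment. We let the first argument of $w$ follow these exchanges, which takes $O(R)$ steps. Each step or exchange alters $\nabla w$ by at most $Ch$. This gives the bounds on $\nabla w$.

Write $\xi^{l-1}+\delta_{x_l'}=\xi^l+\delta_{x_l}$, with $x_0=y$ and $x'_{m+1}=z$. The difference of the two values of $F$ equals $\sum_{l=0}^m[u^F(x'_{l+1},\xi^l)-u^F(x_l,\xi^l)]$. Replace $u^F$ by $w$ and use the first bound.
\end{proof}

A \emph{quadrupole} is a finite signed combination of rearrangements of a configuration, with total mass zero and total dipole moment zero. The entries of $\Hess u^F$ are values of $F$ on quadrupoles of bounded size. Define the source $\cS_\tau$ by
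\[
\partial_\tau u_\tau=(\mathscr L+\Delta)u_\tau+\cS_\tau .
\]
It vanishes if $\xi_y=1$, by the definition of the extended dynamics. It also vanishes if $\xi$ has no hole in $B_3(y)$. Otherwise the contributions of distant edges cancel, and by \eqref{grad} it is the value of $F_\tau$ on a quadrupole of bounded size. By Lemma \ref{lem:taylor},
\begin{equation}\label{source}
|\cS_\tau|\le C\,\sH_j(F_\tau)\,\psi W^{(j)}\,\mathbf 1\{\xi\text{ has a hole in }B_3(y)\}.
\end{equation}

Call $(y,\xi)$ \emph{$s$-admissible} if the first block with $r_k\ge s^{1/8}$ has $K_k\le r_k^{\gamma_0}$. In that case \eqref{env} shows that, $r_0$-whp, the density of $\xi(s)$ at any scale $r\le r_0$ around a given point of $B_{s+r_0}(y)$ is at most $C(n_0^2r^{-d}+n_0r_0^{-\delta})$. Take $r=\sqrt{1+s}\wedge r_0$ and put $\omega_0=r_0^{-\delta/3}$. H\"older's inequality, (W1) and \eqref{source} give
\begin{equation}\label{near}
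\big\|\tilde p_s|\cS_\tau|(y,\xi(s))\big\|_{1/\gamma_1}\le\Big(\frac{n_0^3}{1+s}+\omega_0\Big)\sH_0(F_\tau)\,\tilde p_s\psi(y)\,\Wb_s(y,\xi),
\end{equation}
with room to spare. The constant $\omega_0$ is not integrable against $ds/s$, and this is why renormalization is needed.

\subsection{Two inputs and Duhamel's formula}
The next two lemmas are proved in Subsections \ref{sub:tv} and \ref{sub:rg}.

\begin{lemma}\label{lem:tv}
Let $s\ge L$ and let $(y,\xi)$ be regular on $[s^\kappa,s]$. Let $\mathsf v$ be the total variation distance between the laws at time $s$ started from $\xi$ and from $\xi^{y,y+e}$. Then $\mathsf v^{1-\gamma_1}\le Ls^{-1/2}$. If $s\ge t_*$, then $\mathsf v^{1-\gamma_1}\le s^{-1/2-1/50}$.
\end{lemma}

\begin{lemma}\label{lem:rg}
Let $\omega_j=\omega_0(\log t_0/\log t_j)^2$. There are constants $D_j$, independent of $T$, with $D_0=1$ and $|D_{j+1}-D_j|\le L^{C_d}\omega_j$, such that the following holds. If $t_j\le T$, if $\psi$ has scale $\sqrt{t_j}$ and if $(y,\xi)$ is $t_j$-admissible, then
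\begin{equation}\label{rg}
\big|U_{t_j}\big(\cS_\tau-(D_j-1)\Delta u_\tau\big)\big|\le\omega_j\,\psi\Wb_{t_j}\sup_{\tau-2t_j\le\tau'\le\tau}\|F_{\tau'}\|_j .
\end{equation}
\end{lemma}

For $j=0$ this follows from \eqref{near}, and only $\tau'=\tau$ is involved. We put $D_\infty=\lim D_j$.

Let $s\ge1$, $\alpha\in[s/2,2s]$ and $t\le\tau$. For $0\le v\le t$, let $j(v)$ be the largest $j$ with $4t_j\le\min(s+v,t-v)$, or zero if there is none. Put $\alpha(v)=\alpha+\int_0^vD_{j(v')}dv'$. Differentiating $p_{\alpha(v)}P_{s+v}u_{\tau-v}$ gives
\[
p_\alpha P_su_\tau-p_{\alpha(t)}P_{s+t}u_{\tau-t}=\int_0^tp_{\alpha(v)}P_{s+v}\big(\cS_{\tau-v}-(D_{j(v)}-1)\Delta u_{\tau-v}\big)\,dv .
\]
Suppose that, at time $\tau-v$ and level $j(v)$, the supremum in \eqref{rg} is at most one relative to a function $\psi^v$. Let $(y,\xi)$ be regular on $[s^{1/8},s+t]$. For $j(v)=0$ we use \eqref{near}. For $j=j(v)\ge1$ we factor out $U_{t_j}$ and use \eqref{rg}. By \eqref{env}, admissibility fails with probability at most $e^{-t_j^c}$, and then \eqref{source} suffices. For $k\le2$ we obtain
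\begin{equation}\label{duh}
|\nabla^k(p_\alpha P_su_\tau-p_{\alpha(t)}P_{s+t}u_{\tau-t})|\le C\Wb_s\int_0^t\Big(\omega_{j(v)}+\frac{n_0^3}{s+v}\Big)\frac{\tilde p_{s+v}\psi^v}{(s+v)^{k/2}}\,dv .
\end{equation}

Mixed differences need no renormalization. Let $s\ge L$, let $(y,\xi)$ be regular on $[s^\kappa,s+t]$, and let $\sH_0(F_{\tau-v})\le1$ relative to $\psi^v$. Use Duhamel's formula with $U$, followed by H\"older's inequality, \eqref{near} and Lemma \ref{lem:tv}. This gives
\begin{equation}\label{mix}
|\nabla'\nabla(U_su_\tau-U_{s+t}u_{\tau-t})|\le C\Wb_s\int_0^t\mathsf k(s+v)\,\tilde p_{s+v}\psi^v\,dv,
\end{equation}
where $\mathsf k(s)=Ls^{-1}(\omega_0+n_0^3/s)$ for $s<t_*$, and $\mathsf k(s)=\omega_0s^{-1-1/50}$ for $s\ge t_*$. With $\varepsilon=r_0^{-\delta/4}$ we have
\begin{equation}\label{sums}
\sum_j\omega_j\log t_{j+1}\le\varepsilon,\qquad\int_s^\infty\mathsf k\le\varepsilon+L^2/s,\qquad\int_s^\infty\mathsf k\le s^{-1/50}\ \text{ if }s\ge t_* .
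\end{equation}
Since $\gamma_0\ll\delta$, the number $\varepsilon$ is smaller than every power $L^{-C_d}$ that occurs below.

\subsection{From smoothed to microscopic second differences}

\begin{lemma}\label{lem:step}
There is $L_1=L^{C_d}$ with the following property. Let $s\ge L_1$, $\tau_1=\tau-L-s\ge0$, and let $\psi$ have scale $\sqrt s$. Let $j'$ be the largest level with $4t_{j'}\le s$, or zero, and assume \eqref{rg} up to $j'$. For $j'\le j\le\infty$,
\[
\sH_j(F_\tau)\le L^{-1/5}\sN+L_1\mathsf C_s(F_{\tau_1})+\mathsf B,\qquad \sN=\sup_{\tau_1\le\tau'\le\tau}\big(\sH_j(F_{\tau'})+\|F_{\tau'}\|_{j'}\big).
\]
Here $\mathsf C_s(F)$ is $\sm_s(F)$ plus the supremum of $|\nabla^2p_\alpha P_su^F|/(\psi\Wb_s)$ over $\alpha\in[s/2,2s]$ and pairs regular above $s^\kappa$. The term $\mathsf B$ is the supremum of $\Hess u_\tau/(\psi W^{(j)})$ over the pairs that have a block with $r_k^{20}>s$ at its cap.
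\end{lemma}

\begin{proof}
An entry of $\Hess u_\tau(y,\xi)$ has the form $\sum_la_lF_\tau(\zeta^l)$ for a quadrupole of bounded size. Run $\xi$ and the $\zeta^l$ for a time $t$ in the basic coupling. The variable $X=\sum_la_l\mathrm M(\zeta^l(t))$ has mean zero. For any $Z$, let $Z^x$ be its value after resampling the clocks at $x$. Martingale differences give
\begin{equation}\label{cov}
|\operatorname{Cov}(X,Z)|\le\sum_x\|X-X^x\|_2\,\|Z-Z^x\|_2 .
\end{equation}

Put $R=t^2$. A discrepancy, or a clock influencing $X$, lies at distance $R'\ge R$ with probability at most $e^{-cR'}$. By Lemma \ref{lem:taylor}, (W1) and (W2), Taylor remainders and differences of gradients at that distance have moments at most $R'^C\sN\psi W^{(j)}$. Such events therefore contribute less than $L^{-1}\sN\psi W^{(j)}$ below. The same is true of all events that fail $R$-whp, and we discard them.

\emph{Case 1: some block is at its cap.} Let $k$ be the largest one. We may assume $r_k^{20}\le s$. Take $t=2r_{k+1}^2$. Block $k+1$ is regular. By \eqref{env}, $R$-whp all blocks from $R^c$ up to $r_k$ are good at time $t$, in each of the coupled processes. For a process with a doubly occupied site, apply \eqref{env} before and after the extra hole settles; one of these periods lasts at least $r_{k+1}^2$.

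Connect $\xi(t)$ to the other outcomes, and to its resampled versions, by Lemma \ref{lem:interp}. Choose $c$ so small that the blocks below $R^c$ contribute at most $R$ to the weight. Along these paths the weight is then at most $CR\,r_k^{-B}W^{(j)}(y,\xi)$. Lemma \ref{lem:taylor} with $w=u_{\tau-t}$ writes $\sum_la_lF_{\tau-t}(\zeta^l(t))$ as $\nabla w(y,\xi(t))\cdot X$ plus a remainder. Use \eqref{cov} for the first term. The total is at most $R^{C_d}r_k^{-B}\sN\psi W^{(j)}$. Since $R=4r_k^8$ and $B$ is large, this is less than $L^{-1}\sN\psi W^{(j)}$.

\emph{Case 2: no block is at its cap.} Then $(y,\xi)$ is regular in all blocks, and $W^{(j)}=\Wb_1$ there. Take $t=L$ and $w=U_{L_1}u_{\tau-L-L_1}$. By \eqref{source} and (W1), $\Hess w\le CL_1\sN\psi W^{(j)}$ everywhere, so rare events may again be discarded. At regular pairs, \eqref{near}, \eqref{duh} and \eqref{mix} give
\[
|u_{\tau-L}-w|\le n_0^4\,\sN\psi\Wb_1,\qquad\Hess w\le h\,\psi\Wb_1,\qquad h=\mathsf C_s(F_{\tau_1})+C(\varepsilon+L^2/L_1)\sN .
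\]

Suppose $\zeta$ has a hole in $B_R(y)$ and no double site outside it. Let $\xi^*+\delta_y$ be the rearrangement of $\zeta$ in which $\xi^*$ fills the first sites of $B_R(y)$, in a fixed order. Set
\[
\tilde F(\zeta)=F_{\tau-L}(\zeta)-F_{\tau-L}(\xi^*+\delta_y)-\nabla w(y,\xi^*)\cdot\mathrm M(\zeta-\xi^*-\delta_y)
\]
if $(y,\xi^*)$ is regular with $\Wb_1(y,\xi^*)\le C\Wb_1(y,\xi)$. Set $\tilde F=0$ in all other cases. In a regular configuration the box contains at most $Cn_0^2$ holes. So Lemma \ref{lem:taylor} gives $|\tilde F|\le C(n_0^6\sN+L^{C_d}h)\psi\Wb_1$.

Outside discarded events, all $\zeta^l(L)$ have the same $\xi^*$, and
\[
\sum_la_lF_{\tau-L}(\zeta^l(L))=\sum_la_l\tilde F(\zeta^l(L))+\nabla w(y,\xi^*)\cdot X .
\]
In the last term, replace $\xi^*$ by $\xi(L)$ and use \eqref{cov}. Its expectation is at most $L^{C_d}h\,\psi\Wb_1$. By Lemma \ref{lem:few}, the laws of the $\zeta^l(L)$ are within $n_0^7L^{-1/2}$ of one another in total variation. Altogether
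\[
\Hess u_\tau(y,\xi)\le C\big(n_0^{13}L^{-1/2}\sN+L^{C_d}h\big)\psi W^{(j)} .
\]
The exponent $C_d$ here does not depend on $L_1$. Take $L_1=L^{C_d+3}$.
\end{proof}

\begin{lemma}\label{lem:hess}
There is $C_0=L^{C_d}$ such that the following holds for $\tau\le T$.
\begin{itemize}
\item[(i)] Let $\psi_\tau=\Gamma_{s_0+\tau}$ with $s_0\ge r_0^2$, or $\psi_\tau\equiv1$. If $|u_0|\le\psi_0$, then $\Hess u_\tau\le C_0(1+\tau)^{-1}\psi_\tau W$.
\item[(ii)] If $F=\sum\phi(x)\xi_x$ with $|\nabla^2\phi|\le1$, then $\sH_\infty(F_\tau)$ and $\|F_\tau\|_j$, $t_j\le T$, are at most $C_0$ relative to $\psi\equiv1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\sN_*$ be the best constant for $\tau\le T$. It is finite by \eqref{triv}, which also settles $\tau\le L_1^3$. For larger $\tau$, apply Lemma \ref{lem:step} with $j=\infty$, $s=\tau/4$ and $\psi=\psi_\tau$.

Use \eqref{duh} and \eqref{mix} back to time zero, together with $\tilde p_\tau\psi_{\tau'}\le C\psi_\tau$ for $\tau'\le\tau$. The terms at time zero are bounded by the heat kernel estimates and Lemma \ref{lem:tv}. By \eqref{sums} we get
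\[
\sN\le C(1+\sN_*)/\tau,\qquad\mathsf C_s(F_{\tau_1})\le C\big(L+(\varepsilon+L^2\tau^{-1}\log\tau)\sN_*\big)/\tau .
\]
The pairs in $\mathsf B$ have $W\ge s^{B/20}$, so $\mathsf B\le1/\tau$ by \eqref{triv}. Hence $\sN_*\le\sN_*/2+L^{C_d}$.

(ii) Here $u_0=\phi$ does not depend on $\xi$. So $\mathsf C_s(F)\le1$, and \eqref{mix} gives $\|F_\tau\|_j\le C\sup_{\tau'\le\tau}\sH_\infty(F_{\tau'})$. Apply Lemma \ref{lem:step} with $s=\tau-L$. Use \eqref{triv} for $\mathsf B$ and for small $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:resp}]
Put $s=T^{1/4}$. At $(y,\xi)$ we have $W\le CT^{4\kappa B}$ and $\Wb_s\le C$. By \eqref{source}, (W1) and Lemma \ref{lem:hess}(i),
\[
|u_T-U_su_{T-s}|\le CC_0T^{-3/4+4\kappa B}\psi_T .
\]
Apply \eqref{duh} with $\alpha=s$ and $t=\tau=T-s$. The resulting heat time defines $\alpha(T)$, and $\alpha(T)/T\to D_\infty$. By Lemma \ref{lem:hess}(i) and \eqref{sums}, the error is at most $CC_0(\varepsilon+n_0^3T^{-1/2})T^{-k/2}\psi_T$. This proves (a).

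The argument applies to every $T\ge C_0^{10}$, and also to $\psi\equiv1$. For smaller $T$ we have \eqref{triv}. Thus, for $F$ as in Lemma \ref{lem:hess}(i), all $T\ge1$ and all pairs good above $T^{2\kappa}$,
\begin{equation}\label{gradient}
|\nabla u_T|\le L^{C_d}T^{-1/2}\psi_T,\qquad\text{with $C$ in place of $L^{C_d}$ if $T\ge C_0^{10}$.}
\end{equation}

For (b), bound the source at times below $(T\wedge s_0)^c$ by the second line of \eqref{triv}. Only levels with $t_{j+1}\ge(T\wedge s_0)^c/4$ remain, and over these $\sum\omega_j\log t_{j+1}\le C(q)/\log(T\wedge s_0)$. For (c), use Lemma \ref{lem:hess}(ii) and \eqref{duh} with $k=0$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:tv}}\label{sub:tv}
For $s\le C_0^{20}$ use Lemma \ref{lem:few}. Otherwise put $t=s^{1-\gamma_1}$. By (H), $(y,\xi)$ is good above $t^{2\kappa}$ for the smaller horizon $t$, where all results of this section are available. Total variation decreases in time, so it suffices to bound it at time $t$. We may assume $\xi_y=1$ and $\xi_{y+e}=0$. We must bound $\nabla_eu_t(y,\xi-\delta_y)$ for $|F|\le1$. By \eqref{gradient} it is at most $Ct^{-1/2}$, which is enough for $s\le t_*$.

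Now let $s\ge t_*$, and put $R=t^{2/5}$ and $\ell=t^{5\kappa}$. In this proof the exponents $C$ depend only on $d$ and $B$. By \eqref{env}, $t$-whp two properties hold in $B_{2R}(y)$ for all $v\le R$. First, $W\le t^{C\kappa}$, so that $\Hess u_{t-v}\le t^{-1+C\kappa}$ at $\xi(v)$ and its bounded modifications. Second, since $\ell^{-\delta}\ll q$, every box of side $\ell$ has hole density comparable to $q$.

Let $z$ be the hole of $\xi(v)$ nearest to $y$. Put $\mathsf p_v=\nabla_eu_{t-v}(y,\xi(v)-\delta_z)$ if $|z-y|\le C\ell$, and $\mathsf p_v=0$ otherwise. In the drift of $\mathsf p_v$, the edges outside $B_{C\ell}(y)$ cancel, so the drift is always $O(\ell^d)$. On the above event it is, by \eqref{grad}, the value of $F_{t-v}$ on a quadrupole in that box. Lemma \ref{lem:taylor} gives
\[
|\E\mathsf p_v-\mathsf p_0|\le Rt^{-1+C\kappa},\qquad|\nabla_eu_{t-v}(x,\xi(v)-\delta_x)-\mathsf p_v|\le Rt^{-1+C\kappa},
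\]
the second bound holding $t$-whp for all holes $x\in B_R(y)$.

Each box of side $\ell$ contains a hole adjacent to a hole-free cube of side seven. With probability at least $c$, and independently for distant boxes, that hole walks to the centre of the cube in unit time while no other nearby clock rings. So at each time $v\ge1$, $t$-whp at least $c(R/\ell)^d$ jumps in direction $e$ are allowed in $B_R(y)$. The martingale $F_{t-v}(\xi(v))$ has variance at most one. Therefore
\[
1\ge\int_1^R\E\sum_{x\in B_R(y)}c_{x,x+e}\,|\nabla_eu_{t-v}(x,\xi(v)-\delta_x)|^2\,dv\ge cR(R/\ell)^d\big(\mathsf p_0^2-CR^2t^{-2+C\kappa}\big).
\]
Since $d\ge2$, this gives $|\mathsf p_0|\le t^{-3/5+C\kappa}$, which proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem:rg}}\label{sub:rg}
Assume \eqref{rg} up to level $j$. Let $\|F_{\tau'}\|_{j+1}\le1$ on $[\tau-2t_{j+1},\tau]$, and write $\cD^F=\cS_\tau-(D_j-1)\Delta u_\tau$. We shall find a constant $\mathsf d$ such that
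\begin{equation}\label{goal}
|U_{s_2}(\cD^F-\mathsf d\,\Delta u_\tau)|(y,\xi)\le C(\omega_j\varepsilon^{1/2}+s_1^{-1})\,\psi\Wb_{s_1}
\end{equation}
whenever $(y,\xi)$ is good on $[s_1^{\kappa^2},s_4^2]$.

This suffices, with $D_{j+1}=D_j+\mathsf d$. Indeed, by \eqref{env} a $t_{j+1}$-admissible pair becomes such a pair at time $t_{j+1}-s_2$, $s_1$-whp. On the exceptional event we use \eqref{source}. We conclude by (W1), because $\omega_{j+1}/\omega_j$ is a constant independent of $q$.

The idea is to subtract from $F$ a quadratic statistic with a slowly varying coefficient. Put $\tau_0=\tau-s_1^2$ and
\[
\sA(\xi')=\nabla^2p_{D_js_4}P_{s_4}u_{\tau_0-s_4}(y,\xi'),\qquad\text{so that }|\sA(\xi')|\le C\psi(y)W^{(j+1)}(y,\xi').
\]
Let $\Pi(\zeta)=\sum_x\phi(x)\zeta_x$. Here $\phi=\frac12(x-y)\otimes(x-y)$ on $B_{s_3}(y)$, $\phi=0$ outside $B_{2s_3}(y)$, and $|\nabla^2\phi|\le C$. Let $z(\zeta)$ be the double site of $\zeta$ if there is one, and otherwise the hole nearest to $y$. Define
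\[
\bar F_{\tau_0}(\zeta)=\sA(\zeta-\delta_{z(\zeta)}):\Pi(\zeta),\qquad\bar F_{\tau_0+v}=P_v\bar F_{\tau_0},\qquad G=F-\bar F .
\]
We measure $G$ relative to $\psi'(y')=\psi(y)(1+|y'-y|/s_2)^{1/\gamma_0}$.

\emph{Step 1: a product rule.} Let $(y',\xi')$ be regular on $[(2s_1)^\kappa,2s_4]$, with $|y'-y|\le s_3$. Let $s\le s_2$ and $v\le s_1^2$. We claim that
\begin{equation}\label{product}
P_s\nabla u^{\bar F_{\tau_0+v}}=P_{s+v}\sA:P_s\nabla u^{\Pi_v}+O(s_4^{-1/8})\,\psi\Wb_{s_1}\qquad\text{at }(y',\xi'),
\end{equation}
and that the same holds for the sources in place of the gradients.

By Lemma \ref{lem:tv} at time $s_4$, one exchange changes $\sA$ by at most $Cs_4^{-1/4}\psi\Wb_{s_4}$. A rearrangement in $B_{3s_3}(y)$ consists of $s_3^{C_d}$ exchanges, and by (W2) it preserves regularity above $s_4^\kappa$. In the basic coupling, $s_3$-whp every configuration at which $\sA$ is evaluated is such a rearrangement of $\xi'(s+v)$. Here we use that regular configurations have a hole in $B_{s_3}(y)$, because $s_1\ge t_*$. So $\sA$ may be evaluated at $\xi'(s+v)$. By \eqref{cov}, its covariance with the remaining factor, which is local, is at most $s_3^{C_d}s_4^{-1/4}\psi\Wb_{s_1}$. This proves the claim. One exchange changes $P_{s+v}\sA$ by no more than the error in \eqref{product}, for the same reason.

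\emph{Step 2: $G$ is small.} By finite speed, (W1) and (W2),
\begin{equation}\label{crude}
\sH_{j+1}(G_{\tau'})+\|G_{\tau'}\|_j\le s_3^{d+5}\qquad(\tau_0\le\tau'\le\tau).
\end{equation}
We claim that, for these $\tau'=\tau_0+v$ and for $s\in[s_1,2s_1]$,
\begin{equation}\label{coarse}
\mathsf C_{s_1}(G_{\tau'})\le CC_0\varepsilon,\qquad\sm_s(G_{\tau'})\le CC_0s_1^{-1/50}.
\end{equation}
For $|y'-y|>s_3/4$ this follows from the growth of $\psi'$, since the polynomial bounds on $\bar F$ have exponents independent of $\gamma_0$.

Let $|y'-y|\le s_3/4$. Apply \eqref{duh} to $F$, back to time $\tau_0-s_4$. The resulting heat time is $D_js_4+O(s_1^2)$. Changing it to $D_js_4$, and $y'$ to $y$, costs $O(s_3/\sqrt{s_4})$. Thus
\begin{equation}\label{FA}
\nabla^2p_\alpha P_su_{\tau'}=P_{s+v}\sA+O(\varepsilon)\,\psi\Wb_{s_1}.
\end{equation}
Also, \eqref{mix} with $s+t=t_{j+1}$ gives $\sm_s(F_{\tau'})\le Cs_1^{-1/50}$.

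For $\Pi$ we use the smaller horizon $s_1^3$. By (H), the pairs under consideration are good above $(2s_1)^\kappa$ for that horizon, so no weight appears. Lemma \ref{lem:hess}(ii), \eqref{duh} and \eqref{mix} give
\[
\nabla^2p_\alpha P_su^{\Pi_v}=\nabla^2\phi+O(C_0\varepsilon),\qquad\nabla'\nabla U_su^{\Pi_v}=O(C_0s_1^{-1/50}).
\]
By \eqref{product}, $\bar F$ therefore satisfies \eqref{FA} with $C_0\varepsilon$ in place of $\varepsilon$, and its mixed differences are small as well. Subtracting proves \eqref{coarse}.

Apply Lemma \ref{lem:step} to $G$, with $s=s_1$ and the weight $W^{(j)}$. On the pairs in $\mathsf B$ we have $W^{(j)}\ge s_3^{d+6}W^{(j+1)}$, so $\mathsf B\le s_3^{-1}$ by \eqref{crude}. Bound $\sm_{t_i}(G)$, $i\le j$, by \eqref{mix} with $t=s_1$ and by \eqref{coarse}. Together these give
\[
\|G_{\tau'}\|_j\le\tfrac12\sup_{\tau'-2s_1\le\tau''\le\tau'}\|G_{\tau''}\|_j+CL_1C_0\varepsilon .
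\]
Iterating $s_1/4$ times, starting from \eqref{crude}, yields $\|G_{\tau'}\|_j\le\varepsilon^{1/2}$ on $[\tau-2t_j,\tau]$. Hence \eqref{rg} at level $j$ gives
\begin{equation}\label{DG}
|U_{s_2}\cD^G|(y,\xi)\le C\omega_j\varepsilon^{1/2}\psi\Wb_{s_1}.
\end{equation}

\emph{Step 3: averaging.} Put $\bar\sA=P_{s_2+s_1^2}\sA(\xi)$. By \eqref{product}, $U_{s_2}\cD^{\bar F}=\bar\sA:U_{s_2}\cD^\Pi$ at $(y,\xi)$, up to a negligible error. Affine $\phi$ do not contribute to $\cD^\Pi$. So, for $|y'-y|\le s_3/2$, finite speed shows that $\cD^\Pi(y',\cdot)$ is within $e^{-s_1}$ of the translate $g_{y'}$ of a matrix-valued local function $g$. This function depends only on $j$, and its range and size are at most $s_1^{C_d}$.

Let $r=s_2^{1/40}$. By lattice symmetry, $E_qP_{r^4}g=\mathsf d\,\mathrm{Id}$ for a scalar $\mathsf d$. We have $|\mathsf d|\le CC_0\omega_j$, by \eqref{rg} and Lemma \ref{lem:hess}(ii) for the horizon $s_1^3$. At time $s_2-r^4$ the configuration in $B_{s_2}(y)$ is $r$-whp good above $r^{4\kappa^2}$, with $|f^r|\le r^{-\delta}$. So Lemma \ref{lem:local}, applied to $p_{r^2}g$, gives
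\[
U_{s_2}\cD^\Pi(y,\xi)=\mathsf d\,\mathrm{Id}+O(s_1^{C_d}r^{-\delta})=\mathsf d\,\mathrm{Id}+O(s_1^{-1}).
\]
Finally, the proof of \eqref{FA} with $s=s_2$ gives $U_{s_2}\Delta u_\tau(y,\xi)=\operatorname{tr}\bar\sA+O(\varepsilon)\psi\Wb_{s_1}$. Combining these estimates with \eqref{DG} proves \eqref{goal}. This completes the induction. \qed

\appendix

\section{Two lemmas for sparse holes}

The lemmas below use only \eqref{grad} and \eqref{quad}.

\begin{lemma}\label{lem:few}
Let $\zeta,\zeta'\in\bar\Omega$ differ by a rearrangement in a box of bounded radius around $y$. Suppose they have at most $Cn_0^2$ holes within distance $r_0^{\delta/d}$ of $y$, as is the case when block $-1$ is regular. For $L\le s\le r_0^{\delta/(4d)}$, their laws at time $s$ are within $n_0^7s^{-1/2}$ in total variation.
\end{lemma}

\begin{proof}
There is a hole-free annulus of width $3s^2$ around the box. By finite speed, we may consider only the $n\le Cn_0^2$ holes inside it. Call a configuration \emph{free} if it has no blocked jump and no double site. A double site adds $-4$ to \eqref{virial}. Since $d\ge2$, we have $p_s\le C/s$ and $\int_0^sp_v\,dv\le C\log s$. So \eqref{virial} shows that the expected non-free time in $[0,s]$ is at most $Cn^2\log s$.

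Label the holes of both copies, and let $Z$ be the total $\ell^1$ distance between holes with equal labels. While both copies are free, move equal coordinates together and unequal coordinates independently. At other times let the copies move independently. At free times $Z$ is a martingale with steps $\pm1$, at rate at least four while $Z>0$. At other times it jumps at rate at most $4dn$.

Stop when $Z$ reaches $0$ or $a=\lceil\sqrt s\,\rceil$, and put $m=Cn^3\log s$. Optional stopping for $Z$ shows that $a$ is reached with probability at most $m/a$. Optional stopping for $Z(2a-Z)$ shows that the expected time before stopping, within $[0,s]$, is at most $Cma$. The coupling therefore fails with probability at most $Cm/\sqrt s$.
\end{proof}

\begin{lemma}\label{lem:sparse}
Fix $R\ge4$, and let $q$ be small enough in terms of $R$. Let $L^3/R\le\lambda\le r_0$ and $n_0^{1/2}\le n\le L^{-2d}\lambda^d$. Suppose $\mathsf n_\lambda(x,\xi)\le n$ for $|x|\le\lambda L$. Then, $r_0$-whp, $\mathsf n_\lambda(0,\xi(t))\le C_dn$ for $t\le\lambda^2$, and $\mathsf n_{\lambda/R}(0,\xi(t))\le C_dR^{-d}n$ for $\lambda^2/2\le t\le\lambda^2$.
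\end{lemma}

\begin{proof}
By \eqref{grad}, the drift and the variance rate of $\mathsf n_\lambda(x,\xi(t))$ are at most $C_d\lambda^{-2}\mathsf n_\lambda$. By Freedman's inequality it stays below $C_dn$ up to time $\lambda^2$, for all $|x|\le\lambda L$, $r_0$-whp. We stop the process if this fails.

Let $w=\lambda^{d/2}\varphi_\lambda$, $s=\lambda^2/L^2$ and $G=\int_0^sp_v\,dv$. Apply \eqref{quad} with $J(x,z)=w(x)G(x-z)w(z)$. By the exclusion rule, $\sum_zG(x-z)\xi_z\le Cn^{2/d}\log\lambda$ and $\sum_z|\nabla G(x-z)|\xi_z\le Cn^{1/d}$. Hence the quadratic form is at most $Cn^{1+2/d}\log\lambda$. As in \eqref{virial}, its drift is at most
\[
-2\sum_xw(x)^2i_x+Cn\big(ns^{-d/2}+n^{1/d}\lambda^{-1}\log\lambda\big).
\]
So, given the past, the average of $\sum w^2i$ over a time interval of length $s$ has mean at most $n/L$. These averages are bounded by $Cn$. By Azuma's inequality over $L^2$ intervals, $\lambda^{-2}\int_0^{\lambda^2}\sum w^2i\,dt\le nL^{-1/2}$ holds $r_0$-whp.

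Now write $\mathsf n_{\lambda/R}(0,\xi(t))$ by Duhamel's formula for $\mathscr L\xi=\Delta\xi+\Delta i$. The heat term is at most $C_dR^{-d}n$. The term containing $i$ is at most $C(R)nL^{-1/2}$. The martingale is at most $n^{2/3}$, $r_0$-whp. The last two are smaller than $R^{-d}n$ for small $q$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization II: equations in non-divergence form, \emph{Comm. Pure Appl. Math.} 42 (1989).

\bibitem{BGRS} C. Bahadoran, H. Guiol, K. Ravishankar and E. Saada, Euler hydrodynamics of one-dimensional attractive particle systems, \emph{Ann. Probab.} 34 (2006).

\bibitem{BESS} O. Blondel, C. Erignoux, M. Sasada and M. Simon, Hydrodynamic limit for a facilitated exclusion process, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 56 (2020).

\bibitem{BES} O. Blondel, C. Erignoux and M. Simon, Stefan problem for a nonergodic facilitated exclusion process, \emph{Probab. Math. Phys.} 2 (2021).

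\bibitem{BK} J. Bricmont and A. Kupiainen, Diffusion in energy conserving coupled maps, \emph{Comm. Math. Phys.} 321 (2013).

\bibitem{BR} T. Brox and H. Rost, Equilibrium fluctuations of stochastic particle systems: the role of conserved quantities, \emph{Ann. Probab.} 12 (1984).

\bibitem{ERSS} C. Erignoux, A. Roget, A. Shapira and M. Simon, Hydrodynamic behavior near dynamical criticality of a facilitated conservative lattice gas, arXiv:2403.09324.

\bibitem{EZ} C. Erignoux and L. Zhao, Stationary fluctuations for the facilitated exclusion process, \emph{Electron. J. Probab.} 29 (2024).

\bibitem{GQ} F. Gao and J. Quastel, Moderate deviations from the hydrodynamic limit of the symmetric exclusion process, \emph{Sci. China Ser. A} 46 (2003).

\bibitem{GS} T. Gobron and E. Saada, Couplings, attractiveness and hydrodynamics for conservative particle systems, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 46 (2010).

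\bibitem{HL} D. Hexner and D. Levine, Hyperuniformity of critical absorbing states, \emph{Phys. Rev. Lett.} 114 (2015).

\bibitem{KLS} S. Kim, S. Lee and I. Seo, Facilitated exclusion process in higher dimensions: recurrent structure and transient dynamics, arXiv:2609.18885.

\bibitem{KL} C. Kipnis and C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.

\bibitem{LS} C. Landim and S. Sethuraman, Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$, arXiv:2609.37897.

\bibitem{PS} M. Pierre and D. Schmitt, Blowup in reaction-diffusion systems with dissipation of mass, \emph{SIAM Rev.} 42 (2000).

\bibitem{RPV} M. Rossi, R. Pastor-Satorras and A. Vespignani, Universality class of absorbing phase transitions with a conserved field, \emph{Phys. Rev. Lett.} 85 (2000).

\bibitem{SZ} A.-S. Sznitman and O. Zeitouni, An invariance principle for isotropic diffusions in random environment, \emph{Invent. Math.} 164 (2006).

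\bibitem{T} L. Tartar, Compensated compactness and applications to partial differential equations, in \emph{Nonlinear Analysis and Mechanics: Heriot--Watt Symposium IV}, Pitman, 1979.

\bibitem{Z} L. Zhao, Moderate deviations for the facilitated exclusion process in equilibrium, arXiv preprint, 2025.

\end{thebibliography}

\end{document}
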